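\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,mathtools}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{ass}{Assumption}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bw}{\mathbf{w}}

\title{The Eyring--Kramers law for a class of stochastic damped wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

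\begin{abstract}
We consider stochastic damped wave equations on an interval, with a double-well potential and a small space-time white noise. We prove that the mean time needed to pass from one well to the other is given by the formula predicted by Kramers and Langer, including the prefactor and its dependence on the damping. We also prove that the normalized transition time is asymptotically exponential. The results hold for every positive damping, uniformly for initial values near the first well. The main tool is a contraction estimate for the damped wave dynamics, which is shown to persist over exponentially long times. As far as we know, this is the first proof of the Eyring--Kramers law for a wave equation with damping and noise.
\end{abstract}

\maketitle

\section{Introduction}

A system with two stable states which is subject to weak thermal noise stays near one of them for a very long time, and then moves abruptly to the other. Kramers~\cite{Kramers} computed the rate of these transitions for a particle with inertia and friction. Langer~\cite{Langer} extended the computation to fields, and his formula is the standard prediction for thermal nucleation rates. It has been proved for finite dimensional systems and for parabolic stochastic partial differential equations (SPDEs). In this article we prove it for a field with inertia.

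The model is the stochastic damped wave equation
\begin{equation}\label{eq:intro}
\left\lbrace
\begin{aligned}
&\partial_t^2u+2\gamma\partial_tu=\partial_x^2u-V'(u)+2\sqrt{\gamma\eps}\,\dot W,\qquad t>0,\ x\in(0,L),\\
&\partial_xu(t,0)=\partial_xu(t,L)=0,
\end{aligned}
\right.
\end{equation}
where $\gamma>0$ is the damping parameter, $\eps>0$ is the temperature and $\dot W$ is space-time white noise. The potential $V$ has two wells, located at $0$ and $a_+>0$, and $V(0)=0$. The wells may have different depths. The associated action is
\[
S(u)=\int_0^L\Bigl(\frac12|\partial_xu|^2+V(u)\Bigr)dx.
\]
Let $u_1,\dots,u_J$ be the unstable critical points of $S$ with the least action, denoted by $h$. They need not be constant in space. Each Hessian $\Lambda_j=-\partial_x^2+V''(u_j)$ has one negative eigenvalue $-\omega_j^2$. Set $\Lambda=-\partial_x^2+V''(0)$.

Let $\tau$ be the first time at which $u$ is uniformly close to $a_+$. Our main results, stated in Section~\ref{sec:main}, are that for initial values near the first well, when $\eps\to0$,
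\begin{equation}\label{eq:main_intro}
\frac1{\E[\tau]}\sim\sum_{j=1}^J\frac{\sqrt{\gamma^2+\omega_j^2}-\gamma}{2\pi}\,\bigl|\det(\Lambda_j\Lambda^{-1})\bigr|^{-1/2}\,e^{-h/\eps},
\end{equation}
and that $\tau/\E[\tau]$ converges in law to a standard exponential random variable. See Theorems~\ref{theo:law} and~\ref{theo:mean}. They apply to the quartic double-well potential for all $\gamma>0$ and all $L\ne\pi$.

The starting point is an idea from the work of Lei, Br\'ehier and Gan~\cite{LBG} on the numerical approximation of invariant distributions. The damped wave semigroup decays exponentially in every Sobolev space, and the nonlinearity gains one derivative. When the nonlinearity has a small Lipschitz constant, it follows that solutions driven by the same noise contract. Solutions of the Kolmogorov equation then lose their dependence on the initial value, and errors in the generator can be controlled uniformly in time.

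The smallness condition of~\cite{LBG} excludes a double well, but it holds near the bottom of each well. We show in Proposition~\ref{propo:memory} that this is enough for two solutions to stay together until the transition is completed, although one has to wait for an exponentially long time. Hence the Laplace transform of $\tau$, which solves a stationary Kolmogorov equation, is almost constant in the well. We determine the constant by testing that equation against an explicit function. The argument needs neither capacities nor transition densities, which matters because the dynamics is not reversible and is not smoothing.

We now describe earlier work. For overdamped diffusions in finite dimension, the Eyring--Kramers law was proved in~\cite{BEGK}. For parabolic SPDEs, the exponential order was found in~\cite{FJL}, and the prefactor in~\cite{BG,Barret} in dimension one and in~\cite{BDW,TW} in dimension two. These proofs of the prefactor use variational principles for reversible processes. For underdamped dynamics in finite dimension, H\'erau, Hitrik and Sj\"ostrand~\cite{HHS} obtained the small eigenvalues of the generator, and Lee, Ramil and Seo~\cite{LRS} obtained the mean transition time. The theorem of~\cite{LRS} is the finite dimensional counterpart of~\eqref{eq:main_intro}.

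For stochastic damped wave equations, the quasipotential, which governs the exponential order of exit times, was identified in~\cite{CS}. Ergodicity and convergence rates at fixed temperature are studied for instance in~\cite{Martirosyan,Tolomeo,BDL,LiuLu}. The closest results on prefactors are those of Newhall and Vanden-Eijnden~\cite{NVE} and of Barashkov and Laarne~\cite{BL}. They use transition state theory to compute the frequency at which a stationary solution crosses a dividing surface, in dimension one and in dimensions two and three respectively. This frequency counts recrossings and does not depend on $\gamma$. The dynamical correction is computed in~\cite{BL} for the two dimensional equation without stochastic forcing. We are not aware of an earlier proof of~\eqref{eq:main_intro}.

Several other ideas are borrowed. The Gaussian profile of the test function goes back to Kramers, and is used for non-reversible diffusions in~\cite{LS,LRS}. Reducing metastability to a resolvent equation whose solution is nearly constant in the wells is the approach of~\cite{LMS}. Loss of memory for solutions driven by the same small noise was used for parabolic equations in~\cite{MOS,TW}. The control argument of Section~\ref{sec:proofmean} is of Freidlin--Wentzell type~\cite{FW}.

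Section~\ref{sec:setting} contains the notation and the assumptions. Section~\ref{sec:spde} deals with well-posedness, the Gibbs measure and the noiseless dynamics. The main results are stated in Section~\ref{sec:main} and proved in Section~\ref{sec:proofs}. Two preliminary lemmas are proved in the appendix.

\section{Setting}\label{sec:setting}

\subsection{Notation}

The parameters $L$ and $\gamma$ and the potential $V$, with $V''(0)>0$, are fixed. We write $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(0,L)$ and $|\cdot|_p$ for the $L^p$ norm. All operators carry Neumann boundary conditions. Let $H^\alpha$ be the Sobolev scale associated with $\Lambda=-\partial_x^2+V''(0)$, and let $\HH^\alpha=H^\alpha\times H^{\alpha-1}$. In particular $\|(u,v)\|_{\HH^1}^2=\langle\Lambda u,u\rangle+|v|_2^2$.

Solutions of~\eqref{eq:intro} do not belong to $\HH^1$. We use the separable Banach space $\XX$ of pairs $x=(u,v)$ such that
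\[
u\in\mathcal C([0,L]),\qquad v=\bar v+\partial_x\tilde v,\qquad \bar v\in\R,\quad \tilde v\in\mathcal C([0,L]),\quad \tilde v(0)=\tilde v(L)=0,
\]
with norm $\|x\|=|u|_\infty+|\bar v|+|\tilde v|_\infty$. One has $\HH^1\subset\XX\subset\HH^0$, and the first embedding is compact. Open balls of $\XX$ are denoted by $B(x,R)$. Topological notions refer to $\XX$ unless stated otherwise.

A function on $\XX$ is called cylindrical if it is a smooth function, bounded together with its derivatives, of finitely many coordinates $\langle u,e\rangle$ and $\langle v,e\rangle$ with $e\in H^2$. Two disjoint compact sets are distinguished by finitely many Fourier coefficients. Hence there is a cylindrical function equal to $1$ near the first and to $0$ near the second.

We denote by $P_N$ the Fej\'er means of the cosine series. They are symmetric contractions of $\mathcal C([0,L])$ of finite rank, they fix constants, and they converge strongly to the identity.

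Positive constants $c,C$ do not depend on $\eps$. An event holds \emph{with high probability} if its probability tends to $1$ as $\eps\to0$, uniformly over the initial values under consideration.

\subsection{The damped wave equation semigroup}

Set $A_\gamma(u,v)=(v,-\Lambda u-2\gamma v)$.

\begin{lemma}\label{lem:semigroup}
The semigroup $(e^{tA_\gamma})_{t\ge0}$ is strongly continuous on $\HH^1$ and on $\XX$. There exist $M\ge1$ and $\rho>0$ such that, on both spaces, the norm of $e^{tA_\gamma}$ is at most $Me^{-\rho t}$.
\end{lemma}

The bound on $\HH^1$ is~\cite[Lemma~2.1]{LBG}, whose proof proceeds mode by mode and uses only the positivity of $\Lambda$. The extension to $\XX$ is proved in the appendix.

\subsection{Nonlinearity}

\begin{ass}\label{ass:V}
The potential $V$ is of class $\mathcal C^3$ and has exactly three critical points $0<a_0<a_+$. One has $V(0)=0$, $V''(0)>0$, $V''(a_0)<0$ and $V''(a_+)>0$. For all $y\in\R$,
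\[
yV'(y)\ge cy^4-C,\qquad |V''(y)|\le C(1+y^2).
\]
\end{ass}

Let $h$ be the infimum of $S$ over its critical points in $H^1$ other than the constants $0$ and $a_+$. This set is not empty, since it contains $a_0$.

\begin{ass}\label{ass:S}
The action $S$ has finitely many critical points. Let $u_1,\dots,u_J$ be the critical points other than $0$ and $a_+$ at which $S=h$. Then each operator $\Lambda_j=-\partial_x^2+V''(u_j)$ is injective.
\end{ass}

Both assumptions are in force throughout. They imply the following description of the landscape, which is proved in the appendix.

\begin{lemma}\label{lem:landscape}
The only local minimizers of $S$ are $0$ and $a_+$. The set $\{S<h\}\subset H^1$ has exactly two connected components, $O_-\ni0$ and $O_+\ni a_+$. Each $\Lambda_j$ has exactly one negative eigenvalue $-\omega_j^2$. If $e_j>0$ is the corresponding normalized eigenfunction, then $u_j\pm te_j\in O_\pm$ for small $t>0$.
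\end{lemma}

Set $x_-=(0,0)$, $x_+=(a_+,0)$ and $x_j=(u_j,0)$. The growth rate of the linearized dynamics at $x_j$ is
\[
\kappa_j=\sqrt{\gamma^2+\omega_j^2}-\gamma,\qquad\text{so that}\qquad \kappa_j(\kappa_j+2\gamma)=\omega_j^2.
\]
Define
\[
f(y)=V''(0)y-V'(y),\qquad F(u,v)=(0,f(u)),\qquad U(u)=\int_0^L\Bigl(V(u)-\frac12V''(0)u^2\Bigr)dx.
\]
The functional $U$ is continuous on $\XX$ and bounded below. The energy is
\[
\EE(x)=S(u)+\frac12|v|_2^2=\frac12\|x\|_{\HH^1}^2+U(u),
\]
with $\EE=+\infty$ outside $\HH^1$. Its sublevel sets are compact in $\XX$.

The mapping $F:\XX\to\HH^1$ is Lipschitz continuous on bounded sets. Let $\ell(R)$ be the Lipschitz constant of $F:\XX\to\XX$ on $B(0,R)$. Then $\ell(R)\le C(1+R^2)$, and $\ell(R)\to0$ as $R\to0$ because $f'(0)=0$. We fix $a\in(0,a_+)$ so small that
\begin{equation}\label{eq:small}
M\ell(2a)\le\rho/2,
\end{equation}
and we set $\mathcal A=\{\|x\|\le a\}$. Condition~\eqref{eq:small} is a local version of~\cite[Assumption~2.1]{LBG}. The value of $a$ is decreased once more in Proposition~\ref{propo:gibbs}.

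\subsection{The Wiener process}

Let $W$ be a cylindrical Wiener process on $L^2(0,L)$, and set
\[
Z(t)=2\sqrt\gamma\int_0^te^{(t-s)A_\gamma}(0,dW(s)).
\]
Write $Z=(u,\bar v+\partial_x\tilde v)$. The $n$-th Fourier coefficients of $u$ and $\tilde v$ have variance at most $C(1+n)^{-2}$. Their increments over a time $t\le1$ have variance at most $C(1+n)^{-3/2}t^{1/2}$. Different modes are independent. By the Kolmogorov and Fernique theorems, $Z$ has continuous paths in $\XX$, and
\begin{equation}\label{eq:Z}
\sup_{t\ge0}\E\Bigl[\exp\Bigl(c\sup_{s\in[t,t+1]}\|Z(s)\|^2\Bigr)\Bigr]<\infty.
\end{equation}
For the same reason the Gaussian measure $\mu_\eps=\mathcal N(0,\eps\Lambda^{-1})\otimes\mathcal N(0,\eps I)$ is carried by $\XX$. We refer to~\cite{DPZ} for the standard facts on Gaussian measures used below.

\section{The stochastic damped wave equation}\label{sec:spde}

Equation~\eqref{eq:intro} is understood in the mild sense: $X=(u,\partial_tu)$ satisfies
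\begin{equation}\label{eq:mild}
X(t)=e^{tA_\gamma}x+\int_0^te^{(t-s)A_\gamma}F(X(s))\,ds+\zeta(t),\qquad \zeta=\sqrt\eps Z.
\end{equation}
For any continuous path $\zeta$ with $\zeta(0)=0$, a fixed point argument gives a unique local solution in $\XX$. Gronwall's lemma gives the following stability estimate. Suppose that the solution $X$ with data $(x,\zeta)$ is bounded by $R$ on $[0,T]$. Then the solution $X'$ with data $(x',\zeta')$ satisfies
\begin{equation}\label{eq:stab}
\sup_{[0,T]}\|X-X'\|\le C(R,T)\Bigl(\|x-x'\|+\sup_{[0,T]}\|\zeta-\zeta'\|\Bigr),
\end{equation}
provided that the right-hand side is less than $1$.

We shall also use the following decomposition. Let $x=z_0+\bw_0$ with $\bw_0\in\HH^1$, and let $z(t)=e^{tA_\gamma}z_0+\sqrt\eps Z(t)$. Then $\bw=X-z=(w,\dot w)$ is continuous in $\HH^1$. Denoting by $z^u$ the first component of $z$, one has
\begin{equation}\label{eq:w}
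\ddot w+2\gamma\dot w+S'(w)=b,\qquad b=f(w+z^u)-f(w),\qquad |b|_2\le C\|z\|\bigl(1+|w|_4^2+\|z\|^2\bigr).
\end{equation}

\begin{propo}\label{propo:lyap}
Solutions of~\eqref{eq:mild} are global, and define a strong Markov process on $\XX$. There is a Borel function $\VV:\XX\to[1,\infty)$, bounded on bounded sets and with bounded sublevel sets, and there are $t_0,C_0>0$ such that for small $\eps$
\begin{equation}\label{eq:lyap}
\E_x[\VV(X(t))]\le\frac12\VV(x)+C_0,\qquad x\in\XX,\ t\ge t_0.
\end{equation}
When $\eps=0$, for every $R$ there is $R'$ such that $\|X(t)-e^{tA_\gamma}x\|_{\HH^1}\le R'$ for all $t\ge0$ and $\|x\|\le R$.
\end{propo}

\begin{proof}
Set $G(\bw)=C'+\EE(\bw)+\alpha\langle w,\dot w\rangle+\alpha\gamma|w|_2^2$. If $\alpha>0$ is small and $C'$ is large, then $G\ge1$ and $G$ is comparable to $1+\|\bw\|_{\HH^1}^2+|w|_4^4$. By~\eqref{eq:w} and Assumption~\ref{ass:V},
\begin{align*}
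\frac{dG}{dt}&=-(2\gamma-\alpha)|\dot w|_2^2-\alpha|\partial_xw|_2^2-\alpha\langle w,V'(w)\rangle+\langle b,\dot w+\alpha w\rangle\\
&\le-\bigl(2c_1-C_1\|z\|\bigr)G+C\bigl(1+\|z\|^5\bigr).
\end{align*}
This excludes explosion. The strong Markov property follows from uniqueness and~\eqref{eq:stab}. With $\beta_0=C_1M/\rho$, Gronwall's lemma gives
\[
G(\bw(t))\le e^{\beta_0\|z_0\|}\Bigl(I(0,t)G(\bw_0)+C\int_0^tI(s,t)\bigl(1+\|z_0\|^5+\|\sqrt\eps Z(s)\|^5\bigr)ds\Bigr),
\]
where $I(s,t)=\exp\bigl(-2c_1(t-s)+C_1\sqrt\eps\int_s^t\|Z\|\bigr)$. Taking $\eps=0$ and $\bw_0=0$ proves the last claim.

Split $[s,t]$ into unit intervals and use Lemma~\ref{lem:semigroup}. This gives $\int_s^t\|Z\|\le C(\|Z(s)\|+\sum_{n\le t-s}\Xi_n)$, where $\Xi_0,\Xi_1,\dots$ are independent copies of $\sup_{[0,1]}\|Z\|$, independent of $Z(s)$. By~\eqref{eq:Z}, one has $\E[I(s,t)^4]^{1/4}\le Ce^{-c_1(t-s)}$ for small $\eps$. Hence
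\[
\E[G(\bw(t))^2]^{1/2}\le Ce^{(\beta_0+1)\|z_0\|}\bigl(e^{-c_1t}G(\bw_0)+1\bigr).
\]
Let $\beta=\beta_0+3$. For large $t$ one has $\E[e^{2\beta\|z(t)\|}]^{1/2}\le Ce^{\|z_0\|}$, and therefore
\[
\E\bigl[G(\bw(t))e^{\beta\|z(t)\|}\bigr]\le Ce^{(\beta-1)\|z_0\|}\bigl(e^{-c_1t}G(\bw_0)+1\bigr)\le\frac12G(\bw_0)e^{\beta\|z_0\|}+C_0.
\]
The upper semicontinuous function $\VV(x)=\inf_{\bw\in\HH^1}G(\bw)e^{\beta\|x-\bw\|}$ has the required properties.
\end{proof}

The Gibbs measure is the finite measure $\nu_\eps=e^{-U/\eps}\mu_\eps$, which we do not normalize. We write $\PP_{\nu_\eps}=\int\PP_x\,\nu_\eps(dx)$ and $\iota(u,v)=(u,-v)$.

\begin{propo}\label{propo:gibbs}
\begin{itemize}
\item[(i)] Under $\PP_{\nu_\eps}$, the processes $(X(t))_{t\le T}$ and $(\iota X(T-t))_{t\le T}$ have the same law, for all $T>0$. In particular $\nu_\eps$ is invariant.
\item[(ii)] For every closed set $\mathcal C\subset\XX$ and every $p\ge0$,
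\[
\limsup_{\eps\to0}\eps\log\int_{\mathcal C}(1+\|x\|)^p\,d\nu_\eps\le-\inf_{\mathcal C}\EE.
\]
\item[(iii)] If $a$ is small enough, then $\nu_\eps(\{\|x\|\le\eta\})\to1$ for every $\eta\in(0,a]$.
\end{itemize}
\end{propo}

\begin{proof}
(i) Replace $U$ by $U\circ P_N$, and accordingly $f$ by $P_Nf(P_N\cdot)$. Finitely many modes then solve a Langevin equation with a confining potential, and the others solve independent linear Langevin equations. For these equations the claim is the classical detailed balance property with reversal of momenta. The new nonlinearities are Lipschitz continuous on bounded sets, uniformly in $N$, and they converge to $f$ uniformly on compact sets. So the solutions converge pathwise on $[0,T]$. The densities $e^{-U\circ P_N/\eps}$ are bounded and converge pointwise, and the claim passes to the limit.

(ii) The measures $\mu_\eps$ satisfy the large deviation principle in $\XX$ with good rate function $\frac12\|\cdot\|_{\HH^1}^2$. Since $U$ is continuous and bounded below, the case $p=0$ is the upper bound in Varadhan's lemma. The general case follows by H\"older's inequality.

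(iii) Write $x=\sqrt\eps Y$, where $Y$ has law $\mu_1$. On $\mathcal A$ one has $|U|/\eps\le C\sqrt\eps\|Y\|^3\le Ca\|Y\|^2$. Fernique's theorem and dominated convergence conclude the proof.
\end{proof}

We turn to the flow $\Phi_t$ of the equation with $\eps=0$. As in~\cite[Proposition~3.2]{LBG}, condition~\eqref{eq:small} and Gronwall's lemma give
\begin{equation}\label{eq:local}
\|\Phi_tx\|\le Me^{-\rho t/2}\|x\|\qquad\text{if }M\|x\|\le a.
\end{equation}
The same argument applies at $x_+$. Thus the basins of attraction $\DD_\pm$ of $x_\pm$ are disjoint open subsets of $\XX$, and $\Phi_t\to x_\pm$ uniformly on their compact subsets. Set
\[
K=\{\EE\le h\},\qquad K_\pm=K\cap\DD_\pm,\qquad\mathcal O_\pm=\{(u,v):\ \EE(u,v)<h,\ u\in O_\pm\}.
\]
Near the saddle $x_j$ we use the coordinates
\[
p=\langle u-u_j,e_j\rangle,\qquad q=\langle v,e_j\rangle,\qquad\xi_j^\pm=(\kappa_j+2\gamma)p\pm q.
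\]

\begin{propo}\label{propo:flow}
\begin{itemize}
\item[(i)] Every orbit starting in $\HH^1$ converges in $\HH^1$ to an equilibrium. The energy is strictly decreasing along it, unless the orbit is constant.
\item[(ii)] One has $\mathcal O_\pm\subset\DD_\pm$, and $K$ is the disjoint union of $K_-$, $K_+$ and $\{x_1,\dots,x_J\}$. The compact set $K\setminus\DD_+$ contains no point with $u=a_+$.
\item[(iii)] There is $C$ such that the following holds for all small $\delta_*>0$. If $x\in K$ and $0<\|x-x_j\|\le2\delta_*$, then $p\ne0$ and $x\in\DD_{\operatorname{sign}p}$. Moreover $\xi_j^+$ and $\xi_j^-$ have the sign of $p$, and $\|x-x_j\|\le C|\xi_j^\pm|$.
\end{itemize}
\end{propo}

\begin{proof}
(i) One has $\frac d{dt}\EE=-2\gamma|v|_2^2$, which gives the second claim. The orbit is bounded in $\HH^1$, so $F(\Phi_tx)$ stays in a compact subset of $\HH^1$. By~\eqref{eq:mild} and Lemma~\ref{lem:semigroup}, the orbit is precompact in $\HH^1$. LaSalle's principle and the finiteness of the set of equilibria give the convergence.

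(ii) The sets $\mathcal O_\pm$ are forward invariant, and $x_\pm$ is the only equilibrium in $\mathcal O_\pm$. An orbit starting in $K\setminus\{x_1,\dots,x_J\}$ enters $\mathcal O_-\cup\mathcal O_+$ immediately. This proves the first two claims. Since $\DD_\pm$ are open and disjoint, a point of $K\setminus\{x_1,\dots,x_J\}$ which is a limit of points of $\mathcal O_\pm$ belongs to $\DD_\pm$. The last claim follows by considering $(a_+,sv)$ as $s\uparrow1$.

(iii) Write $u-u_j=pe_j+k^\perp$. One has $\langle\Lambda_jk^\perp,k^\perp\rangle\ge c\|k^\perp\|_{H^1}^2$. The remainder in the second order Taylor expansion of $S$ at $u_j$ is at most $C\delta_*|u-u_j|_2^2$. So $\EE(x)\le h$ implies
\[
|v|_2^2+c\|k^\perp\|_{H^1}^2\le(\omega_j^2+C\delta_*)p^2.
\]
Since $\omega_j<\kappa_j+2\gamma$, this proves the claims about $p$ and $\xi_j^\pm$. The energy of $(u_j+pe_j+sk^\perp,sv)$ is a convex function of $s\in[0,1]$. It is less than $h$ at $s=0$ and at most $h$ at $s=1$. By Lemma~\ref{lem:landscape}, these points lie in $\mathcal O_{\operatorname{sign}p}$ for $s<1$, and we conclude as in (ii).
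\end{proof}

The constant $\delta_*$ is chosen so that the balls $B(x_j,3\delta_*)$ are disjoint, and it is decreased once more in Section~\ref{sec:descent}. The sets
\[
C_\pm=K_\pm\setminus\bigcup_jB(x_j,\delta_*)
\]
are compact. We also fix $\delta_0>0$ such that
\begin{equation}\label{eq:delta0}
M\delta_0\le a,\qquad4\delta_0\le a_+-a,\qquad|u-a_+|_\infty\ge4\delta_0\quad\text{on }K\setminus\DD_+.
\end{equation}

\begin{lemma}\label{lem:track}
Let $\eta>0$. Let $\mathcal C$ be a compact subset of $\DD_\pm$, or the ball $\{\|x\|\le\delta_0\}$ with the sign $-$. There exist $T,\eta'>0$ with the following property. If $\operatorname{dist}(X(0),\mathcal C)\le\eta'$, then with high probability $\|X(T)-x_\pm\|\le\eta$, and on $[0,T]$ the process $X$ stays within distance $\eta$ of $\bigcup_{t\ge0}\Phi_t\mathcal C$.
\end{lemma}

\begin{proof}
The orbits starting in $\mathcal C$ are bounded, and they converge to $x_\pm$ uniformly. Choose $T$ accordingly, and apply~\eqref{eq:stab} and~\eqref{eq:Z}.
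\end{proof}

\section{Transition time and main results}\label{sec:main}

For $\delta>0$, define the transition time
\[
\tau_\delta=\inf\{t\ge0:\ |u(t)-a_+|_\infty\le\delta\}.
\]
The operator $\Lambda_j\Lambda^{-1}-I$ is of trace class, so its Fredholm determinant $\det(\Lambda_j\Lambda^{-1})$ is well defined, and it is not zero. The Kramers--Langer rate is
\[
\Gamma_\eps=\sum_{j=1}^J\Gamma_{j,\eps},\qquad\Gamma_{j,\eps}=\frac{\kappa_j}{2\pi}\bigl|\det(\Lambda_j\Lambda^{-1})\bigr|^{-1/2}e^{-h/\eps}.
\]

\begin{theo}\label{theo:law}
Let Assumptions~\ref{ass:V} and~\ref{ass:S} hold, let $\gamma>0$, and let $\delta\in(0,\delta_0]$. For every $t\ge0$,
\[
\lim_{\eps\to0}\ \sup_{\|x\|\le\delta_0}\bigl|\PP_x(\Gamma_\eps\tau_\delta>t)-e^{-t}\bigr|=0.
\]
\end{theo}

\begin{theo}\label{theo:mean}
Under the same conditions,
\[
\lim_{\eps\to0}\ \sup_{\|x\|\le\delta_0}\bigl|\Gamma_\eps\E_x[\tau_\delta]-1\bigr|=0.
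\]
\end{theo}

Consider the quartic potential $\frac14(y^2-1)^2$, translated so that its left well is at $0$. Its action has finitely many critical points. The nonconstant ones exist only for $L>\pi$, and they are nondegenerate; see~\cite{CI} and~\cite[Section~2]{BG}. For $L>\pi$, the Hessian at the constant $a_0$ has two negative eigenvalues. The proof of Lemma~\ref{lem:landscape} then shows that $a_0$ is not among the $u_j$. So Assumption~\ref{ass:S} holds for all $L\ne\pi$.

For $L<\pi$, the only saddle is $a_0$. One has $h=L/4$, $\omega_1=1$ and
\[
\det(\Lambda_1\Lambda^{-1})=\prod_{n\ge0}\frac{(n\pi/L)^2-1}{(n\pi/L)^2+2}=-\frac{\sin L}{\sqrt2\sinh(\sqrt2L)}.
\]

\begin{cor}
For the quartic potential, Theorems~\ref{theo:law} and~\ref{theo:mean} hold for all $\gamma>0$ and $L\ne\pi$. If $L<\pi$, then
\[
\E_x[\tau_\delta]=\bigl(1+o(1)\bigr)\,\frac{2\pi}{\sqrt{\gamma^2+1}-\gamma}\,\Bigl(\frac{\sin L}{\sqrt2\sinh(\sqrt2L)}\Bigr)^{1/2}e^{L/(4\eps)}.
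\]
\end{cor}

Replacing $\kappa_j$ by $\omega_j^2$ in $\Gamma_\eps$ gives the parabolic rate of~\cite{BG,Barret}. Replacing it by $\omega_j$ gives the rate of transition state theory, which is therefore too large for every $\gamma>0$. We do not treat degenerate saddles, damping that depends on $\eps$, or the renormalized equations in higher dimensions.

\section{Asymptotic analysis}\label{sec:proofs}

Fix $\lambda>0$. For $\delta\in(0,3\delta_0)$, set
\[
g_\delta(x)=\E_x\bigl[e^{-\lambda\Gamma_\eps\tau_\delta}\bigr],\qquad\bar g_\delta=\frac1{\nu_\eps(\mathcal A)}\int_{\mathcal A}g_\delta\,d\nu_\eps.
\]
These quantities take values in $[0,1]$ and are nondecreasing in $\delta$. We shall prove that they converge to $1/(1+\lambda)$.

\subsection{Auxiliary results -- Kolmogorov equation}

Let $X^*$ be the process $\iota X$, where $X$ is started from $\iota X^*(0)$. Its generator acts on cylindrical functions by
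\[
\LL^*\varphi=-\langle v,D_u\varphi\rangle+\langle S'(u)-2\gamma v,D_v\varphi\rangle+2\gamma\eps\operatorname{Tr}D_v^2\varphi.
\]
The next lemma is a weak form of the Kolmogorov equation for $g_\delta$. It requires no regularity of $g_\delta$.

\begin{lemma}\label{lem:kolmogorov}
If $\varphi$ is cylindrical and vanishes on $\{|u-a_+|_\infty\le\delta\}$, then
\[
\lambda\Gamma_\eps\int\varphi\,g_\delta\,d\nu_\eps=-\int(1-g_\delta)\,\LL^*\varphi\,d\nu_\eps.
\]
\end{lemma}

\begin{proof}
Let $\mathsf p_t(x)=\PP_x(\tau_\delta>t)$. The event $\{\tau_\delta>t\}$ is invariant under $\iota$ and under time reversal of $[0,t]$. By Proposition~\ref{propo:gibbs}(i), for every $\psi\in L^1(\nu_\eps)$,
\[
\int\psi\,\mathsf p_t\,d\nu_\eps=\E_{\nu_\eps}\bigl[\psi(X^*(t));\ \tau_\delta>t\bigr].
\]
Apply It\^o's formula to $\varphi(X^*(t\wedge\tau_\delta))$, and note that $\varphi(X^*(\tau_\delta))=0$. Using the identity above with $\psi=\varphi$ and with $\psi=\LL^*\varphi$, we get
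\[
\int\varphi\,\mathsf p_t\,d\nu_\eps=\int\varphi\,d\nu_\eps+\int_0^t\int\mathsf p_s\,\LL^*\varphi\,d\nu_\eps\,ds.
\]
Let $\theta=\lambda\Gamma_\eps$. It remains to integrate against $\theta e^{-\theta t}dt$, since $\int_0^\infty\theta e^{-\theta t}\mathsf p_t\,dt=1-g_\delta$.
\end{proof}

The following result plays the role of the gradient bound of~\cite[Proposition~5.1]{LBG}. Set
\[
K_0=\{x_+\}\cup\bigl(\{\EE\le0\}\setminus\DD_-\bigr).
\]
By Proposition~\ref{propo:flow}, $K_0$ is a compact subset of $\DD_+$, and $\EE>0$ outside $K_0\cup\{x_-\}$.

\begin{propo}\label{propo:memory}
Let $0<\delta'<\delta<\delta''<3\delta_0$. There exists $\eta>0$ such that, uniformly for $\|x\|\le\eta$,
\[
\bar g_{\delta'}-o(1)\le g_\delta(x)\le\bar g_{\delta''}+o(1).
\]
\end{propo}

\begin{proof}
Apply Lemma~\ref{lem:track} to $K_0$, with accuracy $\delta'$. It gives a time $T$ and a closed bounded neighborhood $N$ of $K_0$. By~\eqref{eq:small}, there is $C$ such that
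\begin{equation}\label{eq:psi}
M\ell(\|y\|+a)\le\frac\rho2+\psi(y)\quad\text{for }y\notin N,\qquad\psi(y)=C(1+\|y\|^2)\mathbf 1_{y\notin\mathcal A\cup N}.
\end{equation}
The energy has a positive lower bound outside the interiors of $\mathcal A$ and $N$. So $\int\psi\,d\nu_\eps\to0$, by Proposition~\ref{propo:gibbs}(ii).

Let $X$ start from $x$, and let $X'$ start from the law $\nu_\eps(\cdot\,|\mathcal A)$. Both are driven by the same Wiener process. Let $\sigma$ be the first time at which $X'\in N$, and denote by $\tau'_\delta$ the transition times of $X'$. For any fixed $\eta\in(0,a]$, the following events hold with high probability.
\begin{itemize}
\item[(a)] $\|X'(0)\|\le\eta$.
\item[(b)] $\int_0^t\psi(X'(s))\,ds\le\rho t/2$ for all $t\ge0$.
\item[(c)] If $\sigma<\infty$, then $\tau'_{\delta'}\le\sigma+T$, and $X'$ is bounded on $[\sigma,\sigma+T]$ by a constant which does not depend on $\eta$.
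\end{itemize}
Indeed, (a) follows from Proposition~\ref{propo:gibbs}(iii), and (c) from Lemma~\ref{lem:track} and the strong Markov property. For (b), the law of $X'$ is at most $\PP_{\nu_\eps}/\nu_\eps(\mathcal A)$. The maximal ergodic inequality for the stationary measure $\PP_{\nu_\eps}$ gives
\[
\PP_{\nu_\eps}\Bigl(\sup_{t>0}\frac1t\int_0^t\psi(X(s))\,ds>\frac\rho2\Bigr)\le\frac2\rho\int\psi\,d\nu_\eps\longrightarrow0.
\]

We work on these events, with $\|x\|\le\eta$ and $2M\eta<a$. Let $\Delta=X-X'$. As long as $\|\Delta\|<a$, the mild formulation gives
\[
e^{\rho t}\|\Delta(t)\|\le M\|\Delta(0)\|+\int_0^tM\ell(\|X'(s)\|+a)\,e^{\rho s}\|\Delta(s)\|\,ds.
\]
For $t\le\sigma$, Gronwall's lemma, \eqref{eq:psi} and (b) yield
\[
\|\Delta(t)\|\le M\|\Delta(0)\|\exp\Bigl(-\frac{\rho t}2+\int_0^t\psi(X'(s))\,ds\Bigr)\le2M\eta<a.
\]
By continuity, this bound holds on the whole interval $[0,\sigma]$, even if $\sigma=\infty$. By (c) and~\eqref{eq:stab}, one then has $\|\Delta\|\le C\eta$ on $[0,\sigma+T]$, and hence up to time $\tau'_{\delta'}$.

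Choose $\eta$ such that $C\eta\le\min(\delta-\delta',\delta''-\delta)$. Then $\tau'_{\delta''}\le\tau_\delta\le\tau'_{\delta'}$ with high probability, which proves the claim.
\end{proof}

\subsection{Construction of a test function}

Set $r=\eps^{2/5}$, so that $\sqrt\eps\ll r$ and $r^3\ll\eps$. Let $\chi$ be a smooth even function, equal to $1$ on $[0,1]$, nonincreasing on $[1,2]$ and zero on $[2,\infty)$. Define $\Psi_j:\R\to[0,1]$ by $\Psi_j(-\infty)=1$, $\Psi_j(+\infty)=0$ and
\[
\Psi_j'(\xi)=-c_{j,\eps}\,e^{-\kappa_j\xi^2/(4\gamma\eps)}\chi(\xi/r),\qquad c_{j,\eps}=\bigl(1+o(1)\bigr)\sqrt{\frac{\kappa_j}{4\pi\gamma\eps}}.
\]
Let $d_j=\frac1{2\gamma}(e_j,\kappa_je_j)$ be the unstable direction at $x_j$. Let $\vartheta$ be a random variable with density $-\chi'$ on $[1,2]$.

\begin{propo}\label{propo:test}
There are centered Gaussian random variables $Y_j$ in $\XX$, independent of $\vartheta$ and not depending on $\eps$, and uniformly bounded cylindrical functions $\varphi_\eps$, with the following properties for small $\eps$.
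\begin{itemize}
\item[(i)] The function $\varphi_\eps$ vanishes on $\{|u-a_+|_\infty\le3\delta_0\}$ and on a fixed neighborhood of $K_0$. It is equal to $1$ on a fixed neighborhood of $x_-$.
\item[(ii)] Let $m_j^\pm$ be the law of $x_j\pm r\vartheta d_j+\sqrt\eps Y_j$. In total variation norm,
\[
\Bigl\|(\LL^*\varphi_\eps)\,\nu_\eps-\sum_{j=1}^J\Gamma_{j,\eps}\,(m_j^+-m_j^-)\Bigr\|_{\rm TV}=o(\Gamma_\eps).
\]
\end{itemize}
\end{propo}

\begin{proof}
\emph{Step 1: definition of $\varphi_\eps$.} Choose cylindrical functions, not depending on $\eps$, as follows.
\begin{itemize}
\item For $1\le j\le J$, $\chi_j=1$ near $K\cap\overline{B}(x_j,\delta_*)$ and $\chi_j=0$ near $K\setminus B(x_j,2\delta_*)$.
\item $\chi_0=1$ near $C_-$ and $\chi_0=0$ near $C_+$.
\item $\chi_*=1$ near $K\setminus\DD_+$ and $\chi_*=0$ on $\{|u-a_+|_\infty\le3\delta_0\}$.
\end{itemize}
The last function can be taken to depend on $P_Nu$, for large $N$. Indeed, $|P_Nu-a_+|_\infty\le|u-a_+|_\infty$, while $|P_Nu-a_+|_\infty>3\delta_0$ on the compact set $K\setminus\DD_+$ by~\eqref{eq:delta0}. Set
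\[
\varphi_\eps=\chi_*\Bigl(\chi_0+\sum_{j=1}^J\chi_j\bigl(\Psi_j(\xi_j^-)-\chi_0\bigr)\Bigr).
\]
If $\delta_1>0$ is small, then $\varphi_\eps=\Psi_j(\xi_j^-)$ on $B(x_j,\delta_1)$.

Let $x\in K_\pm$. If $x\in B(x_j,2\delta_*)$, then $\pm\xi_j^-(x)>0$ by Proposition~\ref{propo:flow}(iii). For small $\eps$, the function $\Psi_j(\xi_j^-)$ is therefore equal to $\mathbf 1_{\DD_-}(x)$ on a fixed neighborhood of $x$. If $x$ lies outside all the balls $B(x_j,\delta_*)$, the same is true of $\chi_0$. In all cases, $\varphi_\eps=\mathbf 1_{\DD_-}(x)$ on a fixed neighborhood of $x$ for small $\eps$.

By compactness, there are fixed open sets $\UU_\pm\supset K_\pm\setminus\bigcup_jB(x_j,\delta_1)$ such that, for small $\eps$, $\varphi_\eps=1$ on $\UU_-$ and $\varphi_\eps=0$ on $\UU_+$. For small $\delta_1$, this proves (i).

One has $\LL^*\varphi_\eps=0$ on $\UU_\pm$, and $|\LL^*\varphi_\eps|\le C\eps^{-1}(1+\|x\|^3)$ everywhere. The complement of $\UU_-\cup\UU_+\cup\bigcup_jB(x_j,\delta_1)$ is closed and disjoint from $K$, so the infimum of $\EE$ on it is larger than $h$. By Proposition~\ref{propo:gibbs}(ii), its contribution to (ii) is $o(\Gamma_\eps)$. It remains to study one ball $B(x_j,\delta_1)$. We omit the index $j$ on $\kappa,\omega,e,\Psi,c_\eps$, and we write $\xi=\xi_j^-$ and $k=u-u_j$.

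\emph{Step 2: the generator near the saddle.} One has
\begin{equation}\label{eq:N}
\langle S'(u),e\rangle=-\omega^2p+\mathcal N(k),\qquad|\mathcal N(k)|\le C|k|_\infty^2\quad\text{for }|k|_\infty\le1.
\end{equation}
Since $\omega^2=\kappa(\kappa+2\gamma)$, it follows that $\LL^*\xi=\kappa\xi-\mathcal N(k)$. Therefore
\begin{equation}\label{eq:Lphi}
\LL^*\varphi_\eps=\bigl(\kappa\xi-\mathcal N(k)\bigr)\Psi'(\xi)+2\gamma\eps\Psi''(\xi)
=2\gamma\eps c_\eps e^{-\kappa\xi^2/(4\gamma\eps)}\Bigl(-\frac{\chi'(\xi/r)}r+\frac{\mathcal N(k)\chi(\xi/r)}{2\gamma\eps}\Bigr).
\end{equation}

\emph{Step 3: the Gibbs measure near the saddle.} Use the Cameron--Martin formula and $S'(u_j)=0$. In the variables $(k,v)$,
\[
\nu_\eps=\exp\Bigl(-\frac1\eps\Bigl(h+\frac12\langle(\Lambda_j-\Lambda)k,k\rangle+\mathcal R(k)\Bigr)\Bigr)\mu_\eps(dk,dv),\qquad|\mathcal R(k)|\le C|k|_\infty^3\quad\text{for }|k|_\infty\le1.
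\]
The operator $|\Lambda_j|=\Lambda_j+2\omega^2e\otimes e=(I-2e\otimes e)\Lambda_j$ is positive definite. It satisfies $\det(|\Lambda_j|\Lambda^{-1})=D$, where $D=|\det(\Lambda_j\Lambda^{-1})|$. The formula for the density of equivalent Gaussian measures gives
\[
e^{-\langle(|\Lambda_j|-\Lambda)k,k\rangle/(2\eps)}\mu_\eps=D^{-1/2}\,\mathcal N(0,\eps|\Lambda_j|^{-1})\otimes\mathcal N(0,\eps I).
\]
Under the probability measure on the right, $p$, $q$ and the part of $(k,v)$ orthogonal to $e$ are independent. The variances of $p$ and $q$ are $\eps/\omega^2$ and $\eps$. The orthogonal part has the law of $\sqrt\eps Y^\perp$, for a fixed Gaussian variable $Y^\perp$ in $\XX$. Hence
\[
\nu_\eps=D^{-1/2}e^{-h/\eps}e^{-\mathcal R(k)/\eps}\,\frac\omega{2\pi\eps}\,e^{-(q^2-\omega^2p^2)/(2\eps)}\,dp\,dq\otimes\operatorname{Law}(\sqrt\eps Y^\perp).
\]
Set $\zeta=q-\kappa p$. Direct computations give $d\xi\,d\zeta=2\gamma\,dp\,dq$ and
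\[
\frac{\kappa\xi^2}{4\gamma}+\frac{q^2-\omega^2p^2}2=\frac{\kappa+2\gamma}{4\gamma}\,\zeta^2,\qquad(pe,qe)=\xi d_j+\frac\zeta{2\gamma}\bigl(e,(\kappa+2\gamma)e\bigr).
\]
Let $\zeta_1$ be a centered Gaussian variable with variance $2\gamma/(\kappa+2\gamma)$, independent of $Y^\perp$. Set
\[
Y_j=\frac{\zeta_1}{2\gamma}\bigl(e,(\kappa+2\gamma)e\bigr)+Y^\perp.
\]
The constants combine as follows:
\[
2\gamma\eps\sqrt{\frac\kappa{4\pi\gamma\eps}}\cdot\frac\omega{2\pi\eps}\cdot\frac1{2\gamma}\cdot\sqrt{\frac{4\pi\gamma\eps}{\kappa+2\gamma}}=\frac\omega{2\pi}\sqrt{\frac\kappa{\kappa+2\gamma}}=\frac\kappa{2\pi}.
\]
So, in the parametrization $x=x_j+\xi d_j+\sqrt\eps Y_j$,
\begin{equation}\label{eq:flux}
2\gamma\eps c_\eps e^{-\kappa\xi^2/(4\gamma\eps)}\,\nu_\eps=\bigl(1+o(1)\bigr)\,\Gamma_{j,\eps}\,e^{-\mathcal R(k)/\eps}\,d\xi\otimes\operatorname{Law}(Y_j).
\end{equation}

\emph{Step 4: conclusion.} Suppose that $|\xi|\le2r$ and $x\in B(x_j,\delta_1)$. Then $\sqrt\eps\|Y_j\|\le2\delta_1$ for small $\eps$, and
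\[
\frac{|\mathcal R(k)|}\eps\le C\frac{r^3}\eps+C\sqrt\eps\|Y_j\|^3\le1+C\delta_1\|Y_j\|^2.
\]
Choose $\delta_1$ so small that Fernique's theorem applies to the last bound. By dominated convergence, $e^{-\mathcal R(k)/\eps}\mathbf 1_{B(x_j,\delta_1)}\to1$ in $L^1(\operatorname{Law}(Y_j))$, uniformly in $|\xi|\le2r$.

Now combine~\eqref{eq:Lphi} and~\eqref{eq:flux}. The signed measure $-r^{-1}\chi'(\xi/r)\,d\xi$ is the law of $r\vartheta$ minus the law of $-r\vartheta$. So the first term of~\eqref{eq:Lphi} contributes $\Gamma_{j,\eps}(m_j^+-m_j^-)+o(\Gamma_\eps)$. The second term has total variation at most
\[
C\,\Gamma_\eps\,\frac r\eps\,\E\bigl[(r^2+\eps\|Y_j\|^2)e^{C\delta_1\|Y_j\|^2}\bigr]=O(\eps^{1/5}\Gamma_\eps).
\]
This proves (ii).
\end{proof}

\subsection{Descent from a saddle}\label{sec:descent}

\begin{propo}\label{propo:descent}
Let $\eta\in(0,\delta_0)$, and let $X(0)$ have law $m_j^\pm$. With high probability, $X$ enters the set $\{\|x-x_\pm\|\le\eta\}$ before time $2(\log\eps)^2$. For the sign $-$, it does so before time $\tau_{3\delta_0}$.
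\end{propo}

\begin{proof}
Use the decomposition~\eqref{eq:w} with $\bw_0=x_j\pm r\vartheta d_j$ and $z_0=\sqrt\eps Y_j$. Let $T_\eps=(\log\eps)^2$. By~\eqref{eq:Z}, with high probability $\|z\|\le\eps^{9/20}$ on $[0,T_\eps]$, and we work on this event. Let $\sigma$ be the minimum of $T_\eps$ and of the exit time of $\bw$ from $B(x_j,2\delta_*)$. On $[0,\sigma]$ one has $|b|_2\le C\eps^{9/20}$.

A Taylor expansion gives $\EE(x_j+td_j)=h-\kappa_jt^2/(4\gamma)+O(|t|^3)$. Thus $\EE(\bw_0)\le h-cr^2$ and $\bw_0\in\mathcal O_\pm$. Moreover,
\[
\frac d{dt}\EE(\bw)=-2\gamma|\dot w|_2^2+\langle b,\dot w\rangle\le C\eps^{9/10}.
\]
Since $T_\eps\eps^{9/10}\ll r^2$, the path $\bw$ remains in $\mathcal O_\pm$ on $[0,\sigma]$.

Let $\xi(t)=\xi_j^+(\bw(t))$, so that $|\xi(0)|\ge r$. By~\eqref{eq:w} and~\eqref{eq:N},
\[
\dot\xi=\kappa_j\xi-\mathcal N(w-u_j)+\langle b,e_j\rangle.
\]
Proposition~\ref{propo:flow}(iii) gives $|\mathcal N(w-u_j)|\le C\delta_*|\xi|$, which is at most $\kappa_j|\xi|/4$ if $\delta_*$ is small. Since $\eps^{9/20}\ll r$, we obtain $|\xi(t)|\ge re^{\kappa_jt/2}$ on $[0,\sigma]$. But $\xi$ is bounded on this interval. Hence $\sigma\le C|\log\eps|<T_\eps$, and $\bw(\sigma)\in C_\pm$.

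So $X(\sigma)$ is within distance $\eps^{9/20}$ of $C_\pm$. The strong Markov property and Lemma~\ref{lem:track} give the first claim. For the sign $-$, the path $\bw$ on $[0,\sigma]$ and the orbits starting in $C_-$ lie in $K\setminus\DD_+$. The second claim then follows from~\eqref{eq:delta0}.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:law}}

Let $0<\delta'<\delta<\delta''<3\delta_0$. By Propositions~\ref{propo:test}(i) and~\ref{propo:gibbs}(ii)--(iii),
\[
\int\varphi_\eps\,g_\delta\,d\nu_\eps=\bar g_\delta+o(1).
\]
Lemma~\ref{lem:kolmogorov} and Proposition~\ref{propo:test}(ii) therefore give
\begin{equation}\label{eq:balance}
\lambda\bar g_\delta=\sum_{j=1}^J\frac{\Gamma_{j,\eps}}{\Gamma_\eps}\Bigl(\int g_\delta\,dm_j^+-\int g_\delta\,dm_j^-\Bigr)+o(1).
\end{equation}

Note that $\Gamma_\eps(\log\eps)^2\to0$. Proposition~\ref{propo:descent} thus shows that $\int g_\delta\,dm_j^+\to1$. Combined with the strong Markov property and Proposition~\ref{propo:memory}, it also shows that
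\[
\bar g_{\delta'}-o(1)\le\int g_\delta\,dm_j^-\le\bar g_{\delta''}+o(1).
\]
Insert these bounds in~\eqref{eq:balance}, and use $\bar g_{\delta'}\le\bar g_\delta\le\bar g_{\delta''}$. We get
\[
(1+\lambda)\bar g_{\delta'}\le1+o(1),\qquad(1+\lambda)\bar g_{\delta''}\ge1-o(1).
\]
Every number in $(0,3\delta_0)$ can play the role of $\delta'$, and also the role of $\delta''$. Hence $\bar g_\delta\to1/(1+\lambda)$ for all $\delta\in(0,3\delta_0)$.

Finally, let $\|x\|\le\delta_0$, and let $\eta$ be as in Proposition~\ref{propo:memory}. By Lemma~\ref{lem:track}, \eqref{eq:local} and~\eqref{eq:delta0}, with high probability $\|X(T)\|\le\eta$ and $T<\tau_{3\delta_0}$, for some fixed time $T$. The Markov property and Proposition~\ref{propo:memory} give $g_\delta(x)\to1/(1+\lambda)$, uniformly for $\|x\|\le\delta_0$.

This holds for every $\lambda>0$. By the continuity theorem for Laplace transforms, $\Gamma_\eps\tau_\delta$ converges in law to a standard exponential variable, along any family of initial values in this ball. Theorem~\ref{theo:law} follows. \qed

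\subsection{Proof of Theorem~\ref{theo:mean}}\label{sec:proofmean}

We must show that rare long excursions do not contribute to the mean. Fix $\delta\in(0,\delta_0]$, and let $\sigma$ be the hitting time of
\[
\mathcal B=\{\|x\|\le\delta_0\}\cup\{|u-a_+|_\infty\le\delta\}.
\]

\begin{lemma}\label{lem:return}
For small $\eps$ and all $x\in\XX$, one has $\E_x[\sigma]\le C\bigl(\VV(x)+e^{h/(2\eps)}\bigr)$.
\end{lemma}

\begin{proof}
\emph{Step 1: cheap controls.} Consider the noiseless equation with an additional force $2\sqrt\gamma\,\psi$, where $\psi\in L^2((0,T)\times(0,L))$. We claim that every $x\in\HH^1$ can be steered to the interior of $\mathcal B$ in some time $T$, with $\|\psi\|_{L^2}^2\le h/2$.

Without control, the orbit converges in $\HH^1$ to an equilibrium $\bar x$. If $\bar x=x_\pm$, there is nothing more to do. Otherwise, by Lemma~\ref{lem:landscape}, there are points $x'$ arbitrarily close to $\bar x$ in $\HH^1$ with $\EE(x')<\EE(\bar x)$. Wait until the orbit is close to $\bar x$, and call this time $0$. Let $y_1$ be the first component of the free solution from the current point, and $y_2$ that of the free solution from $x'$. Let $\theta$ be a smooth function of time, equal to $1$ near $0$ and to $0$ near $1$. On $[0,1]$, the function $y=\theta y_1+(1-\theta)y_2$ solves the equation with the force
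\[
2\dot\theta(\dot y_1-\dot y_2)+(\ddot\theta+2\gamma\dot\theta)(y_1-y_2)+V'(y)-\theta V'(y_1)-(1-\theta)V'(y_2).
\]
By continuity of the flow in $\HH^1$, this force is as small as we wish in $L^2$. At time $1$ the energy is less than $\EE(\bar x)$. There are finitely many equilibria, so the procedure ends after a bounded number of steps. This proves the claim.

\emph{Step 2: a uniform lower bound.} For such a control, let $\zeta_\psi(t)=2\sqrt\gamma\int_0^te^{(t-s)A_\gamma}(0,\psi(s))\,ds$. The Cameron--Martin formula and the symmetry of balls give, for every $\eta>0$ and small $\eps$,
\[
\PP\Bigl(\sup_{[0,T]}\|\sqrt\eps Z-\zeta_\psi\|\le\eta\Bigr)\ge e^{-h/(4\eps)}\,\PP\Bigl(\sup_{[0,T]}\|\sqrt\eps Z\|\le\eta\Bigr)\ge\frac12e^{-h/(4\eps)}.
\]
By~\eqref{eq:stab}, each point of $\HH^1$ thus has an open neighborhood in $\XX$ on which $\PP_x(\sigma\le T)\ge\frac12e^{-h/(4\eps)}$, for some $T$ and small $\eps$.

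The set $\mathcal C=\{\VV\le4C_0\}$ is bounded. By the last claim of Proposition~\ref{propo:lyap}, the flow $\Phi_t$ attracts it uniformly to a ball of $\HH^1$, which is compact in $\XX$. Cover this ball by finitely many of the above neighborhoods. By~\eqref{eq:stab}, there is a fixed time at which the process started in $\mathcal C$ lies in their union with high probability. So there is $T\ge t_0$ such that, for small $\eps$,
\[
\PP_x(\sigma\le T)\ge\pi_\eps:=e^{-h/(2\eps)},\qquad x\in\mathcal C.
\]

\emph{Step 3: iteration.} Set $\mathcal W=\VV+2C_0/\pi_\eps$. Use~\eqref{eq:lyap} for $x\notin\mathcal C$, and use~\eqref{eq:lyap} together with Step 2 for $x\in\mathcal C$. In both cases,
\[
\E_x\bigl[\mathcal W(X(T));\ \sigma>T\bigr]\le\mathcal W(x)-C_0.
\]
Iterating gives $C_0\sum_{n\ge0}\PP_x(\sigma>nT)\le\mathcal W(x)$, which proves the lemma.
\end{proof}

We can now prove Theorem~\ref{theo:mean}. All suprema below are taken over $\|x\|\le\delta_0$. Let $t_\eps=1/\Gamma_\eps$, and for an integer $n$ let $\mathsf m_n=\sup_x\E_x[\tau_\delta\wedge n]$, which is finite.

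On the event $\{\tau_\delta>t_\eps\}$, wait for the first visit to $\mathcal B$ after time $t_\eps$. By Lemma~\ref{lem:return} and~\eqref{eq:lyap}, the expectation of this waiting time is at most $Ce^{h/(2\eps)}$. At that visit, either the transition has occurred, or $\|X\|\le\delta_0$. The strong Markov property gives
\[
\mathsf m_n\le\sup_x\E_x[\tau_\delta\wedge t_\eps]+Ce^{h/(2\eps)}+\mathsf m_n\sup_x\PP_x(\tau_\delta>t_\eps).
\]
By Theorem~\ref{theo:law}, uniformly in $x$,
\[
\Gamma_\eps\E_x[\tau_\delta\wedge t_\eps]\to1-e^{-1},\qquad\PP_x(\tau_\delta>t_\eps)\to e^{-1}.
\]
In addition, $\Gamma_\eps e^{h/(2\eps)}\to0$. Hence $\Gamma_\eps\mathsf m_n\le1+o(1)$, uniformly in $n$. Letting $n\to\infty$ gives the upper bound. The lower bound follows from Theorem~\ref{theo:law} and Fatou's lemma. \qed

\appendix

\section{Proofs of Lemmas~\ref{lem:semigroup} and~\ref{lem:landscape}}

\begin{proof}[Proof of Lemma~\ref{lem:semigroup}]
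Let $A^0(u,v)=(v,\partial_x^2u-\gamma^2u-2\gamma v)$. If $(u,v)$ evolves under $A^0$, then $e^{\gamma t}u$ solves the free wave equation. Extend $u$ evenly and $\tilde v$ oddly, with period $2L$. By d'Alembert's formula, $e^{tA^0}$ is strongly continuous on $\XX$, with norm at most $C(1+t)e^{-\gamma t}$.

The difference $(A_\gamma-A^0)(u,v)=(0,(\gamma^2-V''(0))u)$ is bounded from $\XX$ to $\HH^1$. Duhamel's formula reads
\[
e^{tA_\gamma}=e^{tA^0}+\int_0^te^{(t-s)A_\gamma}(A_\gamma-A^0)e^{sA^0}\,ds.
\]
The exponential decay on $\HH^1$ and the embedding $\HH^1\subset\XX$ give the result, after increasing $M$ and decreasing $\rho$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:landscape}]
The constants $0$ and $a_+$ are nondegenerate local minimizers. At every other critical point $u$, the Hessian has a negative eigenvalue. This is clear for $u=a_0$. If $u$ is not constant, then $\partial_xu$ is in the kernel of $-\partial_x^2+V''(u)$ with Dirichlet conditions, and the lowest Neumann eigenvalue is strictly smaller than the lowest Dirichlet one.

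The parabolic flow $\partial_tu=\partial_x^2u-V'(u)$ decreases $S$ and preserves order. Since the critical points are isolated, each of its orbits converges in $H^1$ to one of them~\cite{Henry}. An orbit starting in $\{S<h\}$ must converge to $0$ or $a_+$. So this set has at most two components.

For small $t>0$ one has $S(u_j\pm te_j)<h$. By order preservation, the limits $y^\pm\in\{0,a_+\}$ of the orbits starting from these two points satisfy $y^-\le u_j\le y^+$. Since $u_j\notin\{0,a_+\}$, we get $y^-=0$ and $y^+=a_+$. In particular $h>\max(S(0),S(a_+))$.

The functional $S$ is coercive and satisfies the Palais--Smale condition. If $0$ and $a_+$ were in the same component of $\{S<h\}$, the mountain pass theorem would give a critical value strictly between $\max(S(0),S(a_+))$ and $h$. This contradicts the definition of $h$. So there are exactly two components, and $u_j\pm te_j\in O_\pm$.

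Finally, suppose that $\Lambda_j$ has two negative eigenvalues. A small half-circle in the corresponding eigenspace would then join $u_j+te_j$ to $u_j-te_j$ inside $\{S<h\}$, which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDL}
N.~Barashkov, G.~Di~Ges\`u, and P.~Laarne.
\newblock $L^2$ convergence rates for singular stochastic wave dynamics.
\newblock Preprint arXiv:2610.17815, 2026.

\bibitem{BL}
N.~Barashkov and P.~Laarne.
\newblock Eyring--Kramers law for the hyperbolic $\phi^4$ model.
\newblock Preprint arXiv:2410.03495, 2024.

\bibitem{Barret}
F.~Barret.
\newblock Sharp asymptotics of metastable transition times for one dimensional SPDEs.
\newblock {\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 51(1):129--166, 2015.

\bibitem{BDW}
N.~Berglund, G.~Di~Ges\`u, and H.~Weber.
\newblock An Eyring--Kramers law for the stochastic Allen--Cahn equation in dimension two.
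\newblock {\em Electron. J. Probab.}, 22, 2017.

\bibitem{BG}
N.~Berglund and B.~Gentz.
\newblock Sharp estimates for metastable lifetimes in parabolic SPDEs: Kramers' law and beyond.
\newblock {\em Electron. J. Probab.}, 18, 2013.

\bibitem{BEGK}
A.~Bovier, M.~Eckhoff, V.~Gayrard, and M.~Klein.
\newblock Metastability in reversible diffusion processes I. Sharp asymptotics for capacities and exit times.
\newblock {\em J. Eur. Math. Soc.}, 6(4):399--424, 2004.

\bibitem{CS}
S.~Cerrai and M.~Salins.
\newblock Smoluchowski--Kramers approximation and large deviations for infinite dimensional gradient systems.
\newblock {\em Asymptot. Anal.}, 88(4):201--215, 2014.

\bibitem{CI}
N.~Chafee and E.~F. Infante.
\newblock A bifurcation problem for a nonlinear partial differential equation of parabolic type.
\newblock {\em Applicable Anal.}, 4:17--37, 1974.

\bibitem{DPZ}
G.~Da~Prato and J.~Zabczyk.
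\newblock {\em Stochastic equations in infinite dimensions}.
\newblock Cambridge University Press, second edition, 2014.

\bibitem{FJL}
W.~G. Faris and G.~Jona-Lasinio.
\newblock Large fluctuations for a nonlinear heat equation with noise.
\newblock {\em J. Phys. A}, 15(10):3025--3055, 1982.

\bibitem{FW}
M.~I. Freidlin and A.~D. Wentzell.
\newblock {\em Random perturbations of dynamical systems}.
\newblock Springer, third edition, 2012.

\bibitem{Henry}
D.~Henry.
\newblock {\em Geometric theory of semilinear parabolic equations}, volume 840 of {\em Lecture Notes in Mathematics}.
\newblock Springer, 1981.

\bibitem{HHS}
F.~H\'erau, M.~Hitrik, and J.~Sj\"ostrand.
\newblock Tunnel effect and symmetries for Kramers--Fokker--Planck type operators.
\newblock {\em J. Inst. Math. Jussieu}, 10(3):567--634, 2011.

\bibitem{Kramers}
H.~A. Kramers.
\newblock Brownian motion in a field of force and the diffusion model of chemical reactions.
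\newblock {\em Physica}, 7:284--304, 1940.

\bibitem{LMS}
C.~Landim, D.~Marcondes, and I.~Seo.
\newblock A resolvent approach to metastability.
\newblock {\em J. Eur. Math. Soc.}, 27, 2025.

\bibitem{Langer}
J.~S. Langer.
\newblock Statistical theory of the decay of metastable states.
\newblock {\em Ann. Physics}, 54:258--275, 1969.

\bibitem{LS}
J.~Lee and I.~Seo.
\newblock Non-reversible metastable diffusions with Gibbs invariant measure I: Eyring--Kramers formula.
\newblock {\em Probab. Theory Related Fields}, 182:849--903, 2022.

\bibitem{LRS}
S.~Lee, M.~Ramil, and I.~Seo.
\newblock Eyring--Kramers law for the underdamped Langevin process.
\newblock Preprint arXiv:2503.12610, 2025.

\bibitem{LBG}
Z.~Lei, C.-E. Br\'ehier, and S.~Gan.
\newblock Numerical approximation of the invariant distribution for a class of stochastic damped wave equations.
\newblock Preprint arXiv:2306.13998, 2023.

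\bibitem{LiuLu}
R.~Liu and K.~Lu.
\newblock Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise.
\newblock Preprint arXiv:2608.28459, 2026.

\bibitem{MOS}
F.~Martinelli, E.~Olivieri, and E.~Scoppola.
\newblock Small random perturbations of finite- and infinite-dimensional dynamical systems: unpredictability of exit times.
\newblock {\em J. Statist. Phys.}, 55:477--504, 1989.

\bibitem{Martirosyan}
D.~Martirosyan.
\newblock Exponential mixing for the white-forced damped nonlinear wave equation.
\newblock {\em Evol. Equ. Control Theory}, 3(4):645--670, 2014.

\bibitem{NVE}
K.~A. Newhall and E.~Vanden-Eijnden.
\newblock Metastability of the nonlinear wave equation: insights from transition state theory.
\newblock {\em J. Nonlinear Sci.}, 27:1007--1042, 2017.

\bibitem{Tolomeo}
L.~Tolomeo.
\newblock Unique ergodicity for a class of stochastic hyperbolic equations with additive space-time white noise.
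\newblock {\em Comm. Math. Phys.}, 377:1311--1347, 2020.

\bibitem{TW}
P.~Tsatsoulis and H.~Weber.
\newblock Exponential loss of memory for the 2-dimensional Allen--Cahn equation with small noise.
\newblock {\em Probab. Theory Related Fields}, 177:257--322, 2020.

\end{thebibliography}

\end{document}
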